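\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[HJB equations on convex domains]{$H^2$ regularity and finite element approximation of Hamilton--Jacobi--Bellman equations on convex domains without the Cordes condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the solution of a uniformly elliptic Hamilton--Jacobi--Bellman equation with equicontinuous leading coefficients and source terms in $L^d$ belongs to $H^2(\Omega)$, on every bounded convex domain $\Omega\subset\R^d$. The dimension and the ellipticity ratio are arbitrary, and no Cordes condition is imposed. More generally, $L^p$ data give $W^{2,\min(p,2)}(\Omega)$ solutions for all $p$ above the Escauriaza exponent. The constant depends on $\Omega$ only through its diameter. The exponent $2$ cannot be raised, and $L^d$ is the weakest Lebesgue assumption that works for all ellipticity ratios. For Lipschitz data we deduce the $H^2$ convergence of a uniquely solvable finite element method.
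\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be bounded, open and convex. We study the Sobolev regularity up to the boundary, and the approximation in $H^2(\Omega)$, of the solution of the Hamilton--Jacobi--Bellman (HJB) equation
\begin{equation}\label{hjb}
F[u]:=\sup_{\alpha\in\Lambda}\big[A^\alpha:D^2u+\boldsymbol b^\alpha\cdot\nabla u+c^\alpha u-f^\alpha\big]=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
The data are measurable and the matrices $A^\alpha$ are symmetric. We take $\Lambda$ countable; \cite[Lemma 4.1]{Qiu} reduces the usual uncountable control sets to this case. For all $\alpha\in\Lambda$ and $x,y\in\Omega$ we assume
\begin{gather}
\nu I\le A^\alpha(x)\le\overline\nu I,\qquad |\boldsymbol b^\alpha(x)|+|c^\alpha(x)|\le \overline b,\qquad c^\alpha(x)\le0,\label{ell}\\
|A^\alpha(x)-A^\alpha(y)|\le\omega(|x-y|),\label{cont}
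\end{gather}
where $0<\nu\le\overline\nu$ and $\omega$ is a modulus of continuity. We write $\overline f=\sup_\alpha|f^\alpha|$.

\subsection{Literature review}
Global second order estimates are known in three settings.

\begin{itemize}
\item[(I)] \textbf{Linear or variational equations on convex domains.} The $H^2$ regularity of the Poisson problem is due to Kadlec \cite{Ka}; see also \cite{Ta,Gr}. It rests on the Miranda--Talenti identity
\begin{equation}\label{MT}
\int_\Omega\big((\Delta u)^2-|D^2u|^2\big)\,dx=\int_{\partial\Omega}(\kappa_1+\dots+\kappa_{d-1})|\nabla u|^2\,dS\ge0,
\end{equation}
where $u=0$ on $\partial\Omega$ and the $\kappa_i$ are the principal curvatures. Adolfsson \cite{Ad} and Fromm \cite{Fr} obtained $W^{2,p}$ estimates for $1<p\le2$. Qiu \cite{Qiu} treats linear non-divergence equations with continuous leading coefficients on convex polyhedra in the same range. Cianchi and Maz'ya \cite{CM} extended the method of \eqref{MT} to equations of $p$-Laplace type.

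\item[(II)] \textbf{HJB equations on convex domains under the Cordes condition.} Suppose $|A^\alpha|^2/(\operatorname{Tr}A^\alpha)^2\le1/(d-1+\epsilon)$, with a suitable modification when lower order terms are present. Then \eqref{hjb} is a perturbation of the Poisson problem and \eqref{MT} applies. This is the basis of the $H^2$ theory of Smears and S\"uli \cite{SS}, and of later methods such as \cite{KS,BCDN}. Qiu \cite{Qiu} obtains $W^{2,p}$ well-posedness and finite element convergence on convex polyhedra for $1<p\le 2$, under conditions of Cordes type that depend on $p$. For $d=3$, the class of matrices in \eqref{ell} satisfies the Cordes condition only if $\overline\nu/\nu<4$. Freezing the coefficients does not help, since the condition already restricts constant matrices $A^\alpha$.

\item[(III)] \textbf{HJB equations on smooth domains.} Without the Cordes condition, interior $W^{2,p}$ estimates are due to Caffarelli \cite{Ca} and Escauriaza \cite{Es}. Global estimates on $C^{1,1}$ domains are in \cite{Wi,DKL,Kr13}. On $C^{1,\alpha}$ domains, integrability of the Hessian has been derived from pointwise boundary estimates and a Whitney decomposition \cite{LLZ,DL}. On general convex domains, solutions are differentiable at the boundary \cite{LW}, but their gradients satisfy no uniform H\"older estimate.
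\end{itemize}

This leaves open whether the $H^2$ theory of HJB equations on convex domains needs the Cordes condition at all. We are not aware of an earlier answer even for Pucci's equation with a constant right-hand side on a general convex domain in $\R^3$. We show that, under \eqref{cont}, the condition is not needed.

\subsection{Main contributions}

\subsubsection{Well-posedness}
The main result is Theorem~\ref{thm_main}. Let $p_0=p_0(d,\overline\nu/\nu)<d$ be the exponent of Lemma~\ref{lem_known}. For every $p>p_0$, problem \eqref{hjb} has a unique strong solution, and
\begin{equation}\label{main}
\|u\|_{W^{2,q}(\Omega)}\le C\|\overline f\|_{L^p(\Omega)},\qquad q=\min(p,2).
\end{equation}
In particular, \emph{$\overline f\in L^d(\Omega)$ implies $u\in H^2(\Omega)$}, in every dimension and for every ellipticity ratio. As in \eqref{MT}, the constant does not depend on the shape of $\Omega$. Remark~\ref{rem_sharp} shows that the exponents are optimal. It also shows that the dependence on $\omega$ cannot be removed. For this reason the theorem does not contain the results in (II) with discontinuous $A^\alpha$.

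The endpoint $q=2$ is the real difficulty. If one only uses that $u$ is Lipschitz, each dyadic layer near $\partial\Omega$ contributes a bounded amount to $\int|D^2u|^2$, and these bounds are not summable. The proof has three steps.
\begin{itemize}
\item Step 1. Let $\beta(\xi,r)$ measure the distance of $\partial\Omega$ from its tangent plane at $\xi$ on the scale $r$, in the manner of Jones \cite{Jo}. The slope of $u$ near $\xi$ shrinks by a factor $1-c\beta$ from one scale to the next (Lemma~\ref{lem_slope}). This mechanism is known from \cite{LW,Sa,AN}, where it gives boundary differentiability and the failure of the Hopf lemma. We need a version that is linear in $\beta$ and allows $L^p$ sources.
\item Step 2. We telescope this decay along each exterior normal ray and integrate over the rays, using the curvature of the parallel surfaces as a weight. This controls the square integral of $\beta\times\text{slope}/r$ (Lemma~\ref{lem_key}). It is the main new estimate, and it takes the place of \eqref{MT}.
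\item Step 3. The same quantity drives the distance of $u$ from affine functions, as one sees by comparison with a solution in a half ball (Lemma~\ref{lem_excess}). Related comparisons are used in \cite{LZ}. Interior estimates then bound $D^2u$, as in \cite{LLZ}.
\end{itemize}

\subsubsection{Finite element approximation}
For Lipschitz data, Theorem~\ref{thm_fem} gives a finite element method that consists of one strictly convex minimization and converges in $H^2(\Omega)$, again with no Cordes condition. It combines the linear programming approach to dynamic programming \cite{FV} with an Alexandrov-type penalty, as in the $L^\infty$-convergent method of Gallistl and Tran \cite{GT}. We do not claim optimal convergence rates.

\subsection{Structure of this paper}
Section~\ref{sec_prelim} collects known local estimates and some convex geometry. Section~\ref{sec_principal} proves the global estimate for the principal part of $F$. Section~\ref{sec_hjb} treats \eqref{hjb} and its discretization.

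\section{Assumptions, notations and preliminary results}\label{sec_prelim}

\subsection{Notation}
After rescaling, we assume $\diam\Omega\le1$. We extend $A^\alpha$ to $\R^d$ by composing with the nearest point projection onto $\overline\Omega$. This preserves the ellipticity and \eqref{cont}. Put
\[
H(X,x)=\sup_{\alpha}A^\alpha(x):X,\qquad \M^+(X)=\sup_{\nu I\le A\le\overline\nu I}A:X,\qquad \M^-(X)=-\M^+(-X).
\]
Then $H(0,x)=0$ and
\begin{equation}\label{pucci}
\M^-(X-Y)\le H(X,x)-H(Y,x)\le\M^+(X-Y).
\end{equation}
We write $\delta(x)=\dist(x,\partial\Omega)$ for $x\in\Omega$, and $\avg_B$ for the mean value over $B$. Unless stated otherwise, the positive constants $C$ and $c$ depend only on $d,\nu,\overline\nu,p,\overline b$ and $\omega$.

\subsection{Known estimates}

\begin{lemma}\label{lem_known}
There is $p_0\in[d/2,d)$, depending only on $d$ and $\overline\nu/\nu$, such that the following statements hold for $p_0<p<\infty$, with some $R_0=R_0(d,\nu,\overline\nu,p,\omega)\in(0,1]$.
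\begin{enumerate}
\item[(i)] Let $D$ be an open subset of a ball of radius $r$. If $w\in W^{2,p}_{\rm loc}(D)\cap C(\overline D)$ and $\M^+(D^2w)+\mu|\nabla w|\ge-|g|$ a.e.\ in $\{w>0\}$, then
\[
\sup_Dw\le\sup_{\partial D}w^++Cr^{2-d/p}\|g\|_{L^p(D)}.
\]
Here $C$ depends on $d,\nu,\overline\nu,p$ and an upper bound for $\mu r$.
\item[(ii)] If $r\le R_0$, $v\in W^{2,p}(B_r)$ and $g=H(D^2v,x)$, then
\[
\Big(\avg_{B_{r/2}}\big(|D^2v|+r^{-1}|\nabla v|\big)^p\Big)^{1/p}\le Cr^{-2}\sup_{B_r}|v|+C\Big(\avg_{B_r}|g|^p\Big)^{1/p}.
\]
\item[(iii)] Let $B_r^+$ be a half ball with centre $\xi$ and radius $r\le R_0$, and let $\ell$ be the height above its flat face. The equation $H(D^2v,x)=0$ has a solution $v\in W^{2,p}_{\rm loc}(B_r^+)\cap C(\overline{B_r^+})$ for all continuous boundary data. If such a solution vanishes on the flat face, then for some $t\in\R$,
\[
|v(x)-t\ell(x)|\le C(|x-\xi|/r)^{7/4}\sup_{B_r^+}|v|\qquad\text{in }B_{r/2}^+.
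\]
\item[(iv)] If $\partial\Omega$ is smooth and $\overline f$ is bounded, then \eqref{hjb} has a solution in $W^{2,p}(\Omega)\cap W^{1,p}_0(\Omega)$.
\item[(v)] Let $H_j(X,x)$ and $H_\infty(X,x)$ be measurable in $x$ and satisfy \eqref{pucci}, with $H_\infty(0,\cdot)\in L^p_{\rm loc}$ and $\sup_X|H_j-H_\infty|\to0$ in $L^p_{\rm loc}$. If $u_j,u\in W^{2,p}_{\rm loc}$, $u_j\to u$ locally uniformly and $H_j(D^2u_j,x)=0$ a.e., then $H_\infty(D^2u,x)=0$ a.e.
\end{enumerate}
\end{lemma}

For (i) see \cite{FS,Es,KoS}; the best exponent in (i) was recently determined in \cite{CTW}. For (ii) see \cite{Ca,Es,Sw}. In (iii), solvability is in \cite{CKLS,Sw}. The estimate there is Winter's $W^{2,4d}$ estimate at a flat boundary \cite{Wi}, combined with the embedding $W^{2,4d}\subset C^{1,3/4}$. For (iv) see \cite{DKL,Kr13}, and for (v) see \cite[Section 3]{CCKS}.

\subsection{Two elementary lemmas}

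\begin{lemma}\label{lem_avg}
Let $D\subset\R^d$ be open. Let $\tau:D\to(0,\infty)$ be $\frac12$-Lipschitz, with $\tau\le\frac12\dist(\cdot,\partial D)$. Then, for measurable $\varphi\ge0$,
\[
3^{-d}\int_D\varphi\le\int_D\Big(\avg_{B_{\tau(x)}(x)}\varphi\Big)dx\le3^d\int_D\varphi .
\]
\end{lemma}

\begin{proof}
For fixed $y\in D$, the set $\{x\in D:|x-y|<\tau(x)\}$ contains $B_{2\tau(y)/3}(y)$ and lies in $B_{2\tau(y)}(y)$. On this set $\frac23\tau(y)\le\tau(x)\le2\tau(y)$. Apply Fubini's theorem.
\end{proof}

\begin{lemma}\label{lem_barrier}
Let $B$ be a ball of radius at most $70$ that contains $B_2(w)$. There is $\chi\in C^\infty(\overline B)$ with
\[
c\dist(\cdot,\partial B)\le\chi\le\dist(\cdot,\partial B)\ \text{ in }B,\qquad \M^-(D^2\chi)\ge0\ \text{ in }B\setminus B_1(w).
\]
\end{lemma}

\begin{proof}
Rescale $B$ to the unit ball. Then $|w|\le34/35$, and the excluded ball has radius at least $1/70$. The function $\varphi(x)=(1-|x|^2)/(1-x\cdot w)^2$ is comparable to $1-|x|$. Its critical points in $\overline B$ satisfy $(1-x\cdot w)x=(1-|x|^2)w$. Multiplying by $x$ gives $|x|^2=x\cdot w$, and hence $x=w$. By compactness, $|\nabla\varphi|\ge c$ outside the excluded ball, uniformly in $w$. So $\M^-(D^2e^{\lambda\varphi})\ge\lambda e^{\lambda\varphi}(c\lambda-C)\ge0$ there if $\lambda$ is large. Take a small multiple of $e^{\lambda\varphi}-1$.
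\end{proof}

\subsection{Flatness and curvature of convex domains}
From here to the end of Section~\ref{sec_principal}, we assume that $\partial\Omega$ is smooth, with principal curvatures $\kappa_i>0$. No constant will depend on this regularity.

For $\xi\in\partial\Omega$, let $n=n(\xi)$ be the outer unit normal. Let $\ell(x)=\ell_\xi(x)=(\xi-x)\cdot n$, which is positive in $\Omega$. Put $\Omega_r=\Omega\cap B_r(\xi)$ and
\[
\beta(\xi,r)=r^{-1}\max\big\{\ell(y):y\in\overline{B_r(\xi)}\setminus\Omega\big\}\in(0,1].
\]
We omit $\xi$ when it is fixed. In local arguments we often translate, rotate and rescale so that $\xi=0$, $\ell=x_d$ and $r=1$.

Let $\rho(z)=\dist(z,\Omega)$, a convex function on $\R^d$. Every $z\notin\overline\Omega$ can be written uniquely as $z=\xi+rn(\xi)$, with $\xi=\pi(z)\in\partial\Omega$ and $r=\rho(z)$. In these coordinates
\begin{equation}\label{jac}
dz=J\,dr\,dS(\xi),\qquad J=\prod_{i=1}^{d-1}(1+r\kappa_i),\qquad k(z):=\rho\Delta\rho=\frac{rJ'}{J}\in(0,d-1),
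\end{equation}
where $J'=\partial_rJ$. We have $J\ge1$, and $J'$ is nondecreasing in $r$. For $R>0$ and $R+1\le r\le R+2$ it follows that $1+J'(\xi,R)\le 2J(\xi,r)$. Therefore
\begin{equation}\label{total}
\int_{\partial\Omega}\big(1+J'(\xi,R)\big)\,dS\le2\,|\{\rho<R+2\}|\le C(d,R).
\end{equation}
Let $\overline k(z)$ be the mean of $k$ over $B_{\rho(z)/2}(z)$.

\begin{lemma}\label{lem_plane}
For $\xi\in\partial\Omega$ and $r>0$ there are $y\in\overline{B_r(\xi)}$ and a unit vector $n'$ such that, with $\sigma=|n'-n|$,
\[
\Omega\subset\{x:(x-y)\cdot n'<0\},\qquad \sigma\ge\beta(\xi,r),\qquad 0\le(y-\xi)\cdot n'\le\sigma r .
\]
\end{lemma}

\begin{proof}
Let $y$ be a maximizer in the definition of $\beta$, and separate $y$ from $\Omega$ by a hyperplane with normal $n'$. Since $\xi\in\overline\Omega$, we have $(y-\xi)\cdot n'\ge0$. Moreover $(y-\xi)\cdot n'+\beta r=(y-\xi)\cdot(n'-n)\le\sigma r$.
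\end{proof}

\begin{lemma}\label{lem_upper}
If $z\notin\overline\Omega$ and $z'\in B_{\rho(z)/2}(z)$, then $\overline k(z)\le C\beta(\pi(z'),8\rho(z'))$.
\end{lemma}

\begin{proof}
Put $\xi=\pi(z')$, $R=8\rho(z')$, $\beta=\beta(\xi,R)$ and $r=\rho(z)$. Then $4r\le R\le12r$ and $B_r(z)\subset B_{R/2}(\xi)$. Since $k<d-1$, we may assume $\beta\le1/2$.

Let $x\in B_r(z)$. Then $x\notin\Omega$, so $\ell(x)\le\beta R$. The point $x-(\beta R-\ell(x))n$ lies in $B_R(\xi)$ at height $\beta R$, so it belongs to $\overline\Omega$. Thus $0\le\rho+\ell\le\beta R$ in $B_r(z)$. Let $\zeta\ge0$ be a standard cut-off function that equals $1$ on $B_{r/2}(z)$ and has compact support in $B_r(z)$. Since $\Delta\rho\ge0$,
\[
\int_{B_{r/2}(z)}\Delta\rho\le\int(\rho+\ell)\Delta\zeta\le C\beta r^{d-1}.\qedhere
\]
\end{proof}

The reverse inequality fails in a slab. The next lemma shows that this is the only obstruction.

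\begin{lemma}\label{lem_dich}
Let $\xi\in\partial\Omega$, $r>0$ and $K\ge8$. Then at least one of the following holds, with $C=C(d)$:
\[
\text{\rm(a)}\ \ \Omega_{Kr}\subset\{\ell<2r\};\qquad\qquad\text{\rm(b)}\ \ \beta(\xi,r)\le C\,\overline k(\xi+64Krn).
\]
\end{lemma}

\begin{proof}
Let $\xi=0$ and $r=1$, and take $y,n',\sigma$ from Lemma~\ref{lem_plane}. If $|n'+n|\le1/K$, then for $x\in\Omega_K$ we have $\ell(x)=x\cdot n'-x\cdot(n'+n)<y\cdot n'+1\le2$. This is (a).

Suppose $|n'+n|>1/K$. Write $n'=n\cos\phi+T\sin\phi$, with $0<\phi<\pi$ and a unit vector $T\perp n$. Then $\sin\phi=\sigma|n'+n|/2$. The point $y^*=(y\cdot n'/\sin\phi)T$ lies on both hyperplanes $\{\ell=0\}$ and $\{(x-y)\cdot n'=0\}$, and $|y^*|<2K$.

Put $\phi'=\min(\phi,1/4)$, so that $\sin\phi'\ge\beta/8$. The unit vector $n''=n\cos\phi'+T\sin\phi'$ is a nonnegative combination of $n$ and $n'$. Hence $(x-y^*)\cdot n''<0$ in $\Omega$, and so $\rho(x)\ge(x-y^*)\cdot n''$ for all $x\in\R^d$.

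Let $R=64K$, $z=Rn$ and $\overline x=z+RT/4$. The function $\psi=\rho+\ell$ is convex and nonnegative, it vanishes at $z$, and
\[
\psi(\overline x)\ge\Big(\frac R4-|y^*|-R\tan\frac{\phi'}2\Big)\sin\phi'\ge\frac R{14}\sin\phi'\ge c\beta R .
\]
Let $m(t)$ be the mean of $\psi$ over $\partial B_t(z)$. It is convex and nondecreasing, and $m(0)=0$. By subharmonicity and the divergence theorem,
\[
\psi(\overline x)\le2^d\avg_{B_{R/2}(z)}\psi\le2^dm(R/2)\le2^{d-1}R\,m'(R/2)\le CR^2\avg_{B_{R/2}(z)}\Delta\rho\le CR\,\overline k(z).
\]
This proves (b).
\end{proof}

\section{Global estimate for the principal part}\label{sec_principal}

In this section $p>p_0$, $q=\min(p,2)$ and $u\in W^{2,p}(\Omega)\cap W_0^{1,p}(\Omega)$. Note that $q>1$ and $u\in C(\overline\Omega)$. Put $g=H(D^2u,x)$, and extend $u$ and $g$ by zero.

Fix $s=(p_0+p)/2$. Let $g^*(x)$ be the supremum of $(\avg_B|g|^s)^{1/s}$ over all balls $B$ containing $x$. The maximal theorem gives $\|g^*\|_{L^p(\R^d)}\le C\|g\|_{L^p}$. For $\xi\in\partial\Omega$ define
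\begin{gather*}
U(\xi,r)=\sup_{\Omega_r}|u|,\qquad G(\xi,r)=\Big(\avg_{B_r(\xi)}|g|^s\Big)^{1/s},\\
E(\xi,r)=r^{-2}\min_{t\in\R}\sup_{\Omega_r}|u-t\ell|.
\end{gather*}
The functions $U$, $r^2G$ and $r^2E$ are nondecreasing in $r$, and $G(\xi,r)\le g^*(x)$ for $x\in B_r(\xi)$.

By \eqref{pucci}, $\M^+(\pm D^2u)\ge-|g|$. So Lemma~\ref{lem_known}(i), with exponent $s$, gives the following comparison principle. If $D\subset\Omega_r$ is open, $\psi\in C^2(\overline D)$ and $\M^+(D^2\psi)\le0$ in $D$, then for either sign
\begin{equation}\label{comp}
\pm u\le\psi\ \text{ on }\partial D\quad\Longrightarrow\quad\pm u\le\psi+Cr^2G(r)\ \text{ in }D.
\end{equation}
We put $N=(d-1)\overline\nu/\nu\ge1$, so that $\M^+(\operatorname{diag}(1,\dots,1,-N))=0$.

\subsection{Decay of the slope}

\begin{lemma}\label{lem_lip}
Let $a,\eta\ge0$. If $|u|\le a\ell+\eta$ in $\Omega_r$, then $|u|\le(a+C\eta/r)\ell+Cr^2G(r)$ in $\Omega_{r/2}$.
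\end{lemma}

\begin{proof}
Let $\xi=0$, $r=1$ and $\ell=x_d$. For $y=(y',y_d)\in\Omega_{1/2}$, put
\[
\psi(x)=ax_d+4\eta\big(|x'-y'|^2+N(2x_d-x_d^2)\big).
\]
Then $\M^+(D^2\psi)=0$, and $\psi\ge ax_d+4\eta|x-(y',0)|^2$ in $\overline{\Omega_1}$. Hence $|u|\le\psi$ on $\partial\Omega_1$. Apply \eqref{comp} and evaluate at $y$.
\end{proof}

\begin{lemma}\label{lem_slope}
Let $L=300$, $r_0>0$ and $r_j=L^{-j}r_0$. There are constants $c\in(0,1)$ and $C$ such that the numbers
\begin{equation}\label{rec}
a_0=CU(r_0)/r_0,\qquad a_{j+1}=\big(1-c\beta(r_{j+1})\big)a_j+Cr_jG(r_j)
\end{equation}
satisfy $U(r_j)\le r_ja_j$ for all $j\ge0$.
\end{lemma}

\begin{proof}
We claim that if $a,\eta\ge0$ and $|u|\le a\ell+\eta$ in $\Omega_{Lr}$, then
\begin{equation}\label{onestep}
|u|\le\big(1-c\beta(r)\big)\Big(a+\frac{C_*\eta}{Lr}\Big)\ell+C(Lr)^2G(Lr)\quad\text{in }\Omega_r,
\end{equation}
with a constant $C_*\ge1$. The lemma follows from this claim. Indeed, start from $a=0$ and $\eta=U(r_0)$, and iterate. If $(a,\eta)$ is the pair obtained in $\Omega_{r_j}$, then $a_j=a+C_*\eta/r_j$ bounds $U(r_j)/r_j$ and obeys \eqref{rec}, after enlarging constants.

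To prove \eqref{onestep}, let $\xi=0$, $r=1$, $\ell=x_d$, $\beta=\beta(1)$ and $G=G(L)$. Put $a'=a+C_*\eta/L$ and fix a sign. By Lemma~\ref{lem_lip}, the function $W=a'\ell+\eta'\mp u$ is nonnegative in $\Omega_{150}$ for some $\eta'=CG$.

We use the following observation twice. Let $B\subset B_{150}$ and $w$ be as in Lemma~\ref{lem_barrier}, and let $\mu\ge0$. Suppose that
\begin{equation}\label{hyp}
W\ge\mu\dist(\cdot,\partial B)\quad\text{on }(\partial\Omega\cap B)\cup\big(\Omega\cap\overline{B_1(w)}\big).
\end{equation}
Apply \eqref{comp} with $\psi=a'\ell+\eta'-\mu\chi$ and $D=(\Omega\cap B)\setminus\overline{B_1(w)}$. This gives
\begin{equation}\label{concl}
W\ge c\mu\dist(\cdot,\partial B)-CG\quad\text{in }\Omega\cap B.
\end{equation}

\emph{Step 1: a gain away from the tangent plane.} Take $y,n',\sigma$ from Lemma~\ref{lem_plane}, and put $z=8(n'-n)/\sigma$. Then $z\cdot n'=\ell(z)=4\sigma$. So $(z-y)\cdot n'>0$, and $\overline{B_1(z+n')}$ does not meet $\Omega$. For $x\in\overline\Omega\cap B_5(z)$,
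\[
\ell(x)\ge\ell(x)+(x-y)\cdot n'\ge x\cdot(n'-n)-\sigma\ge2\sigma\ge2\beta .
\]
Since $W\ge a'\ell$ on $\partial\Omega$, condition \eqref{hyp} holds with $B=B_5(z)$, $w=z+n'$ and $\mu=2a'\beta/5$. Let $w_1=z-3n$. After increasing $\eta'$ by $CG$, inequality \eqref{concl} gives
\[
W\ge c_1a'\beta\quad\text{in }\Omega\cap\overline{B_1(w_1)},
\]
where $0<c_1\le1$. Note that $\ell(w_1)\ge3$ and $|w_1|\le11$.

\emph{Step 2: propagation to $\Omega_1$.} Let $x=(x',x_d)\in\Omega_1$, and let $B$ be the ball of radius $70$ centred at $(x',70)$. Then $B\subset B_{150}$ and $\dist(\cdot,\partial B)\le\ell$ in $B$. Also $B_2(w_1)\subset B$, because
\[
|w_1-(x',70)|^2\le12^2-2\cdot70\cdot3+70^2=68^2.
\]
Hence \eqref{hyp} holds with $w=w_1$ and $\mu=c_1a'\beta/70\le a'$. Since $\dist(x,\partial B)=x_d$, inequality \eqref{concl} yields $\pm u(x)\le(1-c\beta)a'x_d+CG$. This is \eqref{onestep}.
\end{proof}

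\subsection{An estimate weighted by curvature}

\begin{lemma}\label{lem_key}
We have
\[
I:=\int_{\{0<\rho<1/2\}}\Big(\frac{\overline k(z)\,U(\pi(z),\rho(z))}{\rho(z)^2}\Big)^qdz\le C\big(\|u\|_{L^\infty}+\|g\|_{L^p}\big)^q .
\]
\end{lemma}

\begin{proof}
If $z'\in B_{\rho(z)/2}(z)$, then $\rho(z')$ is comparable to $\rho(z)$, and $B_{\rho(z)}(\pi(z))\subset B_{8\rho(z')}(\pi(z'))$. Write $\overline k^{\,q}=\overline k\cdot\overline k^{\,q-1}$. Express the first factor as a mean over $z'$, and bound the second by Lemma~\ref{lem_upper}. Then Lemma~\ref{lem_avg} and the identity $kJ=rJ'$ give
\begin{equation}\label{I1}
I\le C\int_{\partial\Omega}\int_0^1J'(r)\,r^{2-q}\,\beta(8r)^{q-1}\Big(\frac{U(8r)}r\Big)^q\frac{dr}r\,dS .
\end{equation}

Fix $\xi\in\partial\Omega$ and $t\in[1,L)$, and put $t_j=L^{-j}t$. Apply Lemma~\ref{lem_slope} with $r_j=8Lt_j$. With $\beta_j=\beta(8t_j)$ and $G_j=G(8Lt_j)$, we obtain
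\[
a_0\le C\|u\|_{L^\infty},\qquad a_{j+1}=(1-c\beta_j)a_j+Ct_jG_j,\qquad U(8t_j)\le8Lt_ja_j .
\]
Let $w_j=J'(t_j)t_j^{2-q}$. Since $J'$ is nondecreasing, $w_{j+1}\le L^{q-2}w_j$. We claim that
\begin{equation}\label{hardy}
\sum_{j\ge0}w_j\beta_j^{q-1}a_j^q\le Cw_0a_0^q+C\sum_{j\ge0}J'(t_j)\,t_j^2\,\frac{G_j^q}{\beta_j}.
\end{equation}

Suppose first that $q=2$. The number $a_{j+1}$ is a convex combination of $a_j$ and $Ct_jG_j/(c\beta_j)$, with weights $1-c\beta_j$ and $c\beta_j$. Squaring gives
\[
c\beta_ja_j^2\le a_j^2-a_{j+1}^2+Ct_j^2G_j^2/\beta_j .
\]
Multiply by $w_j$ and sum. Because $w_j$ is nonincreasing, every partial sum of $\sum_j w_j(a_j^2-a_{j+1}^2)$ is at most $w_0a_0^2$. This proves \eqref{hardy}.

If $q<2$, use $a_j\le a_0+C\sum_{i<j}t_iG_i$. It gives
\[
w_j^{1/q}a_j\le L^{-j(2-q)/q}w_0^{1/q}a_0+C\sum_{i<j}L^{-(j-i)(2-q)/q}w_i^{1/q}t_iG_i .
\]
Young's inequality for convolutions and $\beta_j\le1$ again prove \eqref{hardy}.

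Integrate \eqref{hardy} over $t\in[1,L)$ with respect to $dt/t$, and then over $\xi\in\partial\Omega$. By \eqref{I1}, \eqref{total} and \eqref{jac},
\[
I\le C\|u\|_{L^\infty}^q+C\int_{\{0<\rho<L\}}k(z')\,\frac{G(\pi(z'),8L\rho(z'))^q}{\beta(\pi(z'),8\rho(z'))}\,dz'.
\]
Apply Lemma~\ref{lem_avg} to the last integral. For $z'\in B_{\rho(z)/2}(z)$, the numerator is at most $g^*(z)^q$. By Lemma~\ref{lem_upper}, the denominator is at least $c\overline k(z)$. The mean of $k(z')$ over this ball is $\overline k(z)$, which cancels the denominator. So the integral is at most
\[
C\int_{\{\rho<2L\}}(g^*)^q\,dz\le C\|g\|_{L^p}^q.\qedhere
\]
\end{proof}

\subsection{Distance from affine functions}

\begin{lemma}\label{lem_excess}
Let $0<\theta\le1/2$, $K\ge8$, $0<r\le R_0$ and $z=\xi+64Krn$. Then
\[
E(\theta r)\le C_1\theta^{-1/4}E(r)+C_1\theta^{-2}E(Kr)+C_{\theta,K}\Big(\frac{\overline k(z)\,U(64Kr)}{r^2}+G(Kr)\Big),
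\]
where $C_1$ is independent of $\theta$ and $K$.
\end{lemma}

\begin{proof}
We treat the two cases of Lemma~\ref{lem_dich} separately. In this proof, $C$ is independent of $\theta$ and $K$.

\emph{Case (a).} Let $\xi=0$, $r=1$ and $\ell=x_d$, and let $t$ be a minimizer for $E(K)$. Take $x\in\Omega_{K/2}$ and move from $x$ in the direction $-n$. By (a), we reach a point $x^*\in\partial\Omega\cap B_K$ with $\ell(x)\le\ell(x^*)\le2$. As $u(x^*)=0$, we have $|t|\ell(x)\le|t|\ell(x^*)\le K^2E(K)$. Therefore $U(K/2)\le2K^2E(K)$.

Apply \eqref{comp} in $\Omega_{K/2}$ with
\[
\psi=4K^{-2}U(K/2)\big(|x|^2+(N+1)(4-x_d^2)\big).
\]
This gives $E(1)\le U(1)\le CE(K)+CK^2G(K)$. Since $E(\theta)\le\theta^{-2}E(1)$, the assertion follows.

\emph{Case (b).} By Lemma~\ref{lem_lip}, $|u|\le a\ell+\eta$ in $\Omega_r$, where $a=CU(2r)/r$ and $\eta=Cr^2G(2r)$. Put
\[
B^+=B_r(\xi)\cap\{\ell>0\},\qquad \eta_1=a\beta(r)r+\eta.
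\]
Let $v$ solve $H(D^2v,x)=0$ in $B^+$, with $v=u$ on $\partial B^+$. Recall that $u$ is extended by zero, so $v$ vanishes on the flat face.

By the maximum principle, $|v|\le a\ell+\eta$ in $\overline{B^+}$. On $\overline{B^+}\setminus\Omega$ we have $\ell\le\beta(r)r$, and hence $|v|\le\eta_1$. In particular $|u-v|\le\eta_1$ on $\partial\Omega_r$. By \eqref{pucci} and Lemma~\ref{lem_known}(i),
\begin{equation}\label{close}
|u-v|\le C\eta_1\quad\text{in }\Omega_r.
\end{equation}

Let $t$ be a minimizer for $E(r)$, truncated to the interval $[-a,a]$. Since $|u|\le a\ell+\eta$, we have $|u-t\ell|\le r^2E(r)+\eta$ in $\Omega_r$. On $B^+\setminus\Omega$ we have $|v-t\ell|\le2\eta_1$. Together with \eqref{close}, this gives
\[
\sup_{B^+}|v-t\ell|\le r^2E(r)+C\eta_1.
\]
Apply Lemma~\ref{lem_known}(iii) to $v-t\ell$, and use \eqref{close} once more. We obtain
\[
(\theta r)^2E(\theta r)\le C\theta^{7/4}r^2E(r)+C\eta_1 .
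\]
Finally, $\beta(r)\le C\overline k(z)$ by (b), while $U(2r)\le U(64Kr)$ and $G(2r)\le K^2G(Kr)$.
\end{proof}

\subsection{The global estimate}
Put $\gamma=\min(1,2-d/p)$ if $p\ne d$, and $\gamma=1/2$ if $p=d$.

\begin{theorem}\label{thm_principal}
Under the assumptions of this section,
\begin{gather}
\|D^2u\|_{L^q(\Omega)}+\|u/\delta^\gamma\|_{L^\infty(\Omega)}\le C\|g\|_{L^p(\Omega)},\label{hess}\\
\|\nabla u\|_{L^p(\Omega)}\le CR\|g\|_{L^p(\Omega)}+CR^{-1}\|u\|_{L^\infty(\Omega)}\qquad(0<R\le R_0),\label{grad}
\end{gather}
where $C$ is independent of $\Omega$ and $R$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem_known}(i), $\|u\|_{L^\infty}\le C\|g\|_{L^p}$.

\emph{Step 1: the integral of $E^q$.} For an interval $\mathcal I$, let $\|\cdot\|_{\mathcal I}$ denote the norm of $L^q(\partial\Omega\times\mathcal I;dS\,dr)$. Choose $\theta$ with $C_1\theta^{1/4}\le1/4$, and then $K$ with $C_1\theta^{-2}K^{-1/q}\le1/4$. Put $R_1=\min(R_0,1/(128K))$.

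We have $E\le r^{-2}\|u\|_{L^\infty}$. By \eqref{total}, $\|E\|_{(\varepsilon,\infty)}$ is therefore finite for every $\varepsilon>0$, and $\|E\|_{(\theta R_1,\infty)}\le C\|g\|_{L^p}$. For small $\varepsilon$, Lemma~\ref{lem_excess} gives
\begin{align*}
\|E\|_{(\varepsilon,\theta R_1)}&=\theta^{1/q}\|E(\xi,\theta r)\|_{(\varepsilon/\theta,R_1)}\\
&\le\big(C_1\theta^{1/q-1/4}+C_1\theta^{-2}K^{-1/q}\big)\|E\|_{(\varepsilon,\infty)}+CI^{1/q}+C\|g^*\|_{L^q(\{\rho<1\})}.
\end{align*}
For the last two terms we used \eqref{jac}, $J\ge1$ and $G(\xi,Kr)\le g^*(\xi+rn)$. Since $q\le2$, the bracket is at most $1/2$. Absorb that term, use Lemma~\ref{lem_key}, and let $\varepsilon\to0$. The result is
\begin{equation}\label{Ebound}
\|E\|_{(0,\infty)}\le C\|g\|_{L^p}.
\end{equation}

\emph{Step 2: the Hessian.} For $x\in\Omega$, put $\tau(x)=R_0\delta(x)/2$ and
\[
P(x)=\Big(\avg_{B_{\tau(x)/2}(x)}|D^2u|^q\Big)^{1/q},\qquad g_\tau(x)=\Big(\avg_{B_{\tau(x)}(x)}|g|^p\Big)^{1/p}.
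\]
By Lemma~\ref{lem_avg}, $\|D^2u\|_{L^q}\le C\|P\|_{L^q}$ and $\|g_\tau\|_{L^p}\le C\|g\|_{L^p}$.

Let $Z$ be the set of pairs $(\xi,r)$ such that $\xi-rn(\xi)$ lies in $\Omega$ at distance $r$ from $\partial\Omega$. The map $(\xi,r)\mapsto\xi-rn(\xi)$ sends $Z$ onto $\Omega$. Its Jacobian $\prod_i(1-r\kappa_i)$ lies in $[0,1]$ on $Z$. For $(\xi,r)\in Z$ and $x=\xi-rn(\xi)$, Lemma~\ref{lem_known}(ii) applied to $u-t\ell_\xi$ gives
\[
P(x)\le Cg_\tau(x)+CE(\xi,2r).
\]
Apply the area formula to $((P-Cg_\tau)^+)^q$ and use \eqref{Ebound}. This proves $\|D^2u\|_{L^q}\le C\|g\|_{L^p}$.

\emph{Step 3: the lower order bounds.} Let $x\in\Omega$ satisfy $\delta(x)<R\le1$, and let $\xi$ be a nearest boundary point. Apply Lemma~\ref{lem_slope} with $r_0=2R$, and choose $j$ with $r_{j+1}<2\delta(x)\le r_j$. Then
\begin{equation}\label{crude}
\frac{U(\xi,2\delta(x))}{\delta(x)}\le CR^{-1}\|u\|_{L^\infty}+C\sum_{i<j}r_iG(\xi,r_i).
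\end{equation}
Taking $R=1$ and using $G(\xi,r)\le Cr^{-d/p}\|g\|_{L^p}$, we get $|u|\le C\delta^\gamma\|g\|_{L^p}$. This completes \eqref{hess}.

Now let $R\le R_0$ and $\tau=\min(\delta,R)/2$. The sum in \eqref{crude} is at most $CRg^*(x)$. Hence
\[
\tau(x)^{-1}\sup_{B_{\tau(x)}(x)}|u|\le CR^{-1}\|u\|_{L^\infty}+CRg^*(x)
\]
if $\delta(x)<R$, and the same bound is obvious if $\delta(x)\ge R$. Lemma~\ref{lem_known}(ii) and Lemma~\ref{lem_avg} now give \eqref{grad}.
\end{proof}

\section{Hamilton--Jacobi--Bellman equation}\label{sec_hjb}

\subsection{Well-posedness on convex domains}

\begin{theorem}\label{thm_main}
Let $\Omega\subset\R^d$, $d\ge2$, be bounded, open and convex, and assume \eqref{ell} and \eqref{cont}. Let $p_0<p<\infty$, $q=\min(p,2)$ and $\overline f\in L^p(\Omega)$. Then \eqref{hjb} has exactly one solution $u\in W^{2,p}_{\rm loc}(\Omega)\cap C(\overline\Omega)$. It belongs to $W^{2,q}(\Omega)\cap W_0^{1,p}(\Omega)$, and
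\begin{equation}\label{final}
\|u\|_{W^{2,q}(\Omega)}+\|u\|_{W^{1,p}(\Omega)}+\|u/\delta^\gamma\|_{L^\infty(\Omega)}\le C\|\overline f\|_{L^p(\Omega)}.
\end{equation}
The constant depends only on $d,\nu,\overline\nu,p,\overline b,\omega$ and an upper bound for $\diam\Omega$. In particular, if $\overline f\in L^d(\Omega)$, then $u\in H^2(\Omega)$.
\end{theorem}

\begin{proof}
Since $c^\alpha\le0$, any two functions $v_1,v_2\in W^{2,p}_{\rm loc}(\Omega)$ satisfy
\begin{equation}\label{diff}
F[v_1]-F[v_2]\le\M^+(D^2(v_1-v_2))+\overline b\,|\nabla(v_1-v_2)|\quad\text{a.e.\ in }\{v_1>v_2\}.
\end{equation}
By Lemma~\ref{lem_known}(i), this gives uniqueness. Since $|F[0]|\le\overline f$, it also gives $\|u\|_{L^\infty}\le C\|\overline f\|_{L^p}$ for the solution.

\emph{Step 1.} Suppose that $\partial\Omega$ is smooth and positively curved, and that $\overline f$ is bounded. Lemma~\ref{lem_known}(iv) provides a solution $u\in W^{2,p}(\Omega)$. The function $g=H(D^2u,x)$ satisfies $|g|\le\overline f+\overline b(|\nabla u|+|u|)$. By \eqref{grad},
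\[
\|g\|_{L^p}\le CR\|g\|_{L^p}+CR^{-1}\|\overline f\|_{L^p}.
\]
A fixed small $R$ gives $\|g\|_{L^p}\le C\|\overline f\|_{L^p}$. Now \eqref{final} follows from Theorem~\ref{thm_principal}.

\emph{Step 2.} In general, choose smooth, positively curved convex domains $\Omega^j\subset\Omega$ that exhaust $\Omega$; see \cite{Sch}. Let $f^\alpha_j$ be the truncation of $f^\alpha$ at the levels $\pm j$. Let $u_j$ be the corresponding solution in $\Omega^j$, extended by zero.

By Step 1, $u_j$ satisfies \eqref{final} in $\Omega^j$ with a constant independent of $j$. In particular $|u_j|\le C\delta^\gamma\|\overline f\|_{L^p}$ in $\Omega$. By Lemma~\ref{lem_known}(ii), the sequence is also bounded in $W^{2,p}$ on each compact subset of $\Omega$, for large $j$. So a subsequence converges to a function $u$ weakly in $W^{1,p}_0(\Omega)$ and $W^{2,p}_{\rm loc}(\Omega)$, strongly in $W^{1,p}_{\rm loc}(\Omega)$, and locally uniformly. The limit satisfies \eqref{final} by lower semicontinuity. Hence it is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$.

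It remains to pass to the limit in the equation. Put
\[
H_j(X,x)=\sup_\alpha\big[A^\alpha:X+\boldsymbol b^\alpha\cdot\nabla u_j+c^\alpha u_j-f_j^\alpha\big],
\]
and define $H_\infty$ in the same way with $u$ and $f^\alpha$. Then
\[
\sup_X|H_j-H_\infty|\le\overline b\big(|\nabla(u_j-u)|+|u_j-u|\big)+(\overline f-j)^+\to0\quad\text{in }L^p_{\rm loc}(\Omega).
\]
Lemma~\ref{lem_known}(v) gives $F[u]=0$ almost everywhere.
\end{proof}

\begin{remark}[Sharpness]\label{rem_sharp}
Standard examples show that the theorem cannot be improved in three respects.

(a) \emph{The exponent $2$.} In a plane sector of angle $\vartheta\in(\pi/2,\pi)$, consider $r^{\pi/\vartheta}\sin(\pi\phi/\vartheta)$ multiplied by a cut-off function. It has bounded Laplacian, but it is not in $W^{2,q}$ for $q\ge2/(2-\pi/\vartheta)$. This threshold tends to $2$ as $\vartheta\to\pi$. Adding variables gives examples in every dimension.

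(b) \emph{The exponent $d$.} Let $\overline\nu/\nu>d-1$ and $\mu=1-(d-1)\nu/\overline\nu$. The function $w=1-|x|^\mu$ satisfies $\M^+(D^2w)=0$ in $B_1\setminus\{0\}$. Replace it in $B_\varepsilon$ by a paraboloid, so that the result $w_\varepsilon$ is $C^{1,1}$. Then $w_\varepsilon\to w\ne0$, while $\|\M^+(D^2w_\varepsilon)\|_{L^p}\le C\varepsilon^{\mu-2+d/p}$. So \eqref{main} fails for $p<d/(2-\mu)$. This threshold tends to $d$ as $\overline\nu/\nu\to\infty$.

(c) \emph{The modulus $\omega$.} For $d\ge3$, Le, Sun and Tran \cite{LST} showed that even for linear equations there is no interior $W^{1,1}$ estimate that depends only on the ellipticity constants.
\end{remark}

\subsection{A finite element method that converges in $H^2$}
In this subsection we assume that $A^\alpha,\boldsymbol b^\alpha,c^\alpha$ and $f^\alpha$ are bounded and Lipschitz on $\Omega$, uniformly in $\alpha$. Constants may now depend on $\Omega$ and on the data.

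Let $V_h\subset W^{2,\infty}(\Omega)$ be finite dimensional spaces such that
\begin{equation}\label{approx}
\inf_{\chi\in V_h}\|v-\chi\|_{W^{2,d}(\Omega)}\le Ch\|v\|_{W^{3,d}(\Omega)}\qquad\text{for all }v\in W^{3,d}(\Omega).
\end{equation}
For example, take the restrictions to $\Omega$ of $C^1$ tensor product splines of degree at least two on a grid of size $h$. The mesh need not fit the boundary. Define
\[
\mathcal R(v)=\|F[v]^+\|_{L^d(\Omega)}+\|v^-\|_{L^\infty(\partial\Omega)}.
\]
By \eqref{diff} and Lemma~\ref{lem_known}(i), there is $C_0$ such that $u-v\le C_0\mathcal R(v)$ in $\Omega$ for all $v\in W^{2,d}(\Omega)$. Fix $\lambda\ge2C_0|\Omega|+1$ and put $\Phi(v)=\int_\Omega v+\lambda\mathcal R(v)$. For a parameter $\varepsilon_h>0$, the method is
\begin{equation}\label{fem}
u_h=\operatorname*{arg\,min}_{v\in V_h}\Big(\Phi(v)+\varepsilon_h\|v\|_{H^2(\Omega)}^2\Big).
\end{equation}

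\begin{theorem}\label{thm_fem}
Problem \eqref{fem} is strictly convex and has a unique solution for every $h$. If $\varepsilon_h\to0$ and $h^{1/(2d)}/\varepsilon_h\to0$ as $h\to0$, then
\[
\|u-u_h\|_{H^2(\Omega)}\to0\qquad\text{and}\qquad\|u-u_h\|_{L^1(\Omega)}=o(\varepsilon_h).
\]
\end{theorem}

\begin{proof}
The functional $\Phi$ is convex and Lipschitz on $W^{2,d}(\Omega)$. Since $\int(v-u)=\|v-u\|_{L^1}-2\int(u-v)^+$, the choice of $\lambda$ gives
\begin{equation}\label{coerc}
\Phi(v)-\int_\Omega u\ge\|v-u\|_{L^1(\Omega)}.
\end{equation}
Unique solvability follows.

We construct an approximate supersolution by mollification, following Krylov \cite{Kr00}. Theorem~\ref{thm_main} with $p>d$ gives $u\in H^2(\Omega)\cap W^{1,p}(\Omega)$ and $|u|\le C\delta$. Lemma~\ref{lem_known}(ii) and Lemma~\ref{lem_avg} then give, for $0<t<1$,
\begin{equation}\label{blow}
\|u\|_{W^{2,d}(\{\delta>t\})}\le C+C\Big(\int_{\{\delta>t/2\}}\delta^{-d}\Big)^{1/d}\le Ct^{1/d-1}.
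\end{equation}
Assume $B_{2a}(0)\subset\Omega$, and let $\varphi\ge0$ be a mollifier supported in $B_1$. For $0<t<1/2$, put
\[
v_t(x)=\int u(X)\varphi(y)\,dy,\qquad X=(1-t)x+tay .
\]
For $x\in\overline\Omega$, convexity gives $\delta(X)\ge at$, and clearly $|X-x|\le Ct$. For each $\alpha$, the bracket in \eqref{hjb} is nonpositive at almost every $X$. Since the data are Lipschitz,
\[
F[v_t](x)\le Ct\int\big(1+|u|+|\nabla u|+|D^2u|\big)(X)\,\varphi(y)\,dy .
\]
Also $|v_t|\le Ct$ on $\partial\Omega$ and $\|v_t-u\|_{L^1}\le Ct$. By \eqref{blow}, we obtain
\[
\Phi(v_t)-\int_\Omega u\le Ct^{1/d},\qquad\|v_t\|_{W^{3,d}(\Omega)}\le Ct^{1/d-2}.
\]
Because $u\in H^2(\Omega)$, the continuity of translations and dilations in $L^2$ shows that $v_t\to u$ in $H^2(\Omega)$ as $t\to0$.

Take $t=h^{1/2}$ and apply \eqref{approx} to $v_t$. This produces $\chi_h\in V_h$ with $\chi_h\to u$ in $H^2(\Omega)$ and $\Phi(\chi_h)-\int_\Omega u\le Ch^{1/(2d)}$. By \eqref{coerc} and the minimality of $u_h$,
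\begin{equation}\label{last}
\|u_h-u\|_{L^1}+\varepsilon_h\|u_h\|_{H^2}^2\le Ch^{1/(2d)}+\varepsilon_h\|\chi_h\|_{H^2}^2 .
\end{equation}
Hence $u_h\to u$ in $L^1(\Omega)$ and $\limsup_{h\to0}\|u_h\|_{H^2}\le\|u\|_{H^2}$. So $u_h\to u$ weakly in $H^2(\Omega)$, and therefore strongly. Dividing \eqref{last} by $\varepsilon_h$ gives the $L^1$ estimate.
\end{proof}

\end{document}
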